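\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CS}{\operatorname{CS}}
\def\theenumi{\roman{enumi}}
\def\labelenumi{(\theenumi)}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title[Gropes of every height]{Gropes of every height, Chern--Simons
potentials and the slicing of knots and links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A knot is constructed which bounds symmetric gropes and Whitney towers of every
height in the 4--ball, but bounds no locally flat disk whose Alexander module is
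generated by that of the knot. The same construction gives a two-component link
which bounds gropes of every height and is not slice in any rational homology
ball. The obstruction is a lower bound on second Betti numbers, obtained from a
Chern--Simons potential in a fixed positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Schneiderman \cite{S1} proved that a knot bounds gropes of every \emph{class} in
the 4--ball, or Whitney towers of every \emph{order}, exactly when its Arf
invariant vanishes. Measuring complexity by \emph{height} gives the much finer
filtration of Cochran, Orr and Teichner \cite{COT}, which is nontrivial at every
step \cite{CoT}. The question for height that corresponds to Schneiderman's
theorem is whether a knot or link bounding gropes of every height must be
topologically slice.

This paper gives a negative answer for links, and a partial one for knots. Call a
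knot $K$ \emph{homologically ribbon} if it bounds a locally flat disk in some
integral homology 4--ball, with exterior $V$, such that
\[
H_1(S^3\setminus K;\Z[t^{\pm1}])\longrightarrow H_1(V;\Z[t^{\pm1}])
\]
is onto. Ribbon knots and homotopy ribbon knots have this property.

\begin{thm}\label{main}
The following exist in $S^3$.
\begin{enumerate}
\item A knot which bounds embedded framed gropes of every height in $B^4$ and is
not homologically ribbon.
\item A two-component link which bounds disjointly embedded framed gropes of
every height in $B^4$ and is not topologically slice in any rational homology
4--ball.
\end{enumerate}
\end{thm}

These examples also bound Whitney towers of every height \cite{S2}, and they are
$(n)$-solvable for all $n$ \cite[Theorem~8.11]{COT}. By (ii), the grope, Whitney
tower and solvable filtrations of two-component links have nontrivial
intersection, even modulo rational concordance. By (i), either the same
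filtrations of the topological knot concordance group have nontrivial
intersection, or the topological slice--ribbon conjecture fails already at the
level of Alexander modules.

\subsubsection*{Remark} For knots this falls short of a complete answer. It is
\emph{not} proved here that the knot in (i) fails to be slice. The hypothesis on
the Alexander module is used only in \ref{sec:cover}, to control the homology of
one branched cover.

\subsection*{Two lemmas}
Section~\ref{sec:model} associates a compact 4--manifold $X_\Lambda$ to each
finite subgraph $\Lambda$ of a covering space of the wedge of three circles. It
comes with a map $X_\Lambda\to\Lambda$. The manifold associated to the wedge
itself is called $X$. Say that $\Lambda$ is \emph{dense} if it has more than
twice as many edges as vertices.

\begin{lem}\label{count}
Let $\Lambda_1,\dots,\Lambda_n$ be dense, and let the $X_{\Lambda_i}$ be
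disjointly embedded in a closed 4--manifold $Z$. Let $\Theta$ be the wedge of
circles obtained from $\coprod\Lambda_i$ by identifying all vertices. If
$\coprod X_{\Lambda_i}\to\Theta$ extends over $Z$, then for every prime $p\geq5$
\[
n\leq(18p+1)\dim H_2(Z;\F_p).
\]
\end{lem}

The second lemma is deduced from the first, and assumes no map to a graph.

\begin{lem}\label{embed}
There is no closed 4--manifold $Z\supset X$ such that $H_2(Z;\Q)=0$ and
$H_1(X;\Q)\to H_1(Z;\Q)$ is injective.
\end{lem}

The closest earlier work is OpenAI's disproof of the disk embedding conjecture
\cite{O1,O2}, together with its example of a marked 3--manifold having no filling
homotopy equivalent to a graph \cite{O3}. The scheme of Section~\ref{sec:count}
is taken from there: impose triple commutator relations in a plumbing, cut along
3--manifolds, assign Chern--Simons potentials to the cuts, and compare Koszul
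classes modulo $p$th powers. Sections \ref{sec:edge}--\ref{sec:one} are a version
of the tensor obstruction of \cite{O2}, proved here in full.

Those papers use a map to a graph and the vanishing of $H_2$. The exterior of a
slice disk need not admit such a map. One can be found on long pieces of a
covering space, by means of Kielak's work on RFRS groups \cite{Ki}, but closing
up these pieces creates a bounded amount of $H_2$. (For related recent work on
RFRS and parafree groups see \cite{FLS,TI}.) This is why the count in
Lemma~\ref{count} is needed. In \cite{O1,O2} the prime is chosen after the cuts,
so it could not serve in such a count. The new ingredients are a potential
defined directly in characteristic $p$ (Section~\ref{sec:pot}) and a valuation
which makes the obstruction additive (\ref{sec:many}).

\subsection*{Outline}
The manifolds $X_\Lambda$ and the gropes are constructed in
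Section~\ref{sec:model}, and the potentials in Section~\ref{sec:pot}.
Lemmas~\ref{count} and \ref{embed} are proved in Sections~\ref{sec:count} and
\ref{sec:embed}, and Theorem~\ref{main} in Section~\ref{sec:main}. Manifolds are
topological and oriented, and submanifolds are locally flat. Transversality is
used as in \cite[Chapter~9]{FQ}.

\section{The model and its gropes}\label{sec:model}

\subsection{The relations}
Take an unlink in $S^3$ with components $c_h$, $h\in\{\pm1,\pm2,\pm3\}$, and
$\lambda_1,\dots,\lambda_9$. Let $z_h$ and $l_i$ be their based meridians. For
each of the twenty subsets $\{h_1,h_2,h_3\}$ of the six labels, ordered in any
way, form the word
\begin{equation}\label{word}
w=[[w_1,w_2],w_3],\qquad w_i=[l_{3i},[l_{3i-1},[l_{3i-2},z_{h_i}]]].
\end{equation}
An iterated commutator bounds a grope with genus one stages whose tips are its
letters. Embed these twenty gropes disjointly in the complement of the unlink, as
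in \cite{CT}, so that each tip is a small meridian capped by a meridional disk and
the boundaries $R_1,\dots,R_{20}$ represent the words \eqref{word}. Then:
\begin{itemize}
\item[(a)] The $R_r$ bound disjoint Seifert surfaces in the complement of the
unlink.
\item[(b)] If any one $\lambda_i$ is erased, the $R_r$ bound disjoint disks near
the union of the gropes and their caps on $\lambda_i$.
\end{itemize}
For (b), surger successively the stages between the tip $l_i$ and the bottom.

\subsection{The plumbings}
Let $X_0$ be $B^4$ with 0-framed 2--handles attached along the $\lambda_i$ and
the $R_r$. The $c_h$ bound disjoint standard disks in $B^4$, with product
neighborhoods $D^2\times D^2$.

In a covering space of the wedge of three circles, the half-edges at each vertex
are labelled $\pm1,\pm2,\pm3$. Given a finite subgraph $\Lambda$, take a copy of
$X_0$ for each vertex. For each edge, identify the product neighborhoods labelled
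by its two halves, exchanging the factors. The result is $X_\Lambda$.

The boundary of $X_\Lambda$ is a union of connected \emph{faces} $Q_v$, one for
each vertex, glued along tori $T_e$, one for each edge. The face $Q_v$ is obtained
from $\partial X_0$ by removing neighborhoods of the $c_h$ used at $v$. If $e$
has halves $h$ and $\bar h$, then $z_h,z_{\bar h}$ is a basis of $H_1(T_e)$, and
$z_{\bar h}$ is the longitude of $c_h$. The map $X_\Lambda\to\Lambda$ is an
isomorphism on fundamental groups. It sends a collar of $T_e$ in the boundary
across $e$, and the rest of $Q_v$ to $v$.

\subsection{Infection}\label{sec:infection}
Plumbing $B^4$ to itself three times gives $\natural^3S^1\times B^3$, the
exterior of the standard disks for a three-component unlink. Together with the
$\lambda_i$ this makes a twelve-component unlink $O$. So $M=\partial X$ is the
0-surgery on the link
\[
L=O\cup R_1\cup\dots\cup R_{20},
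\]
which has $m=32$ components and vanishing linking numbers. The loops $z_h$ are
null-homotopic in $S^3\setminus O$. The map $H_1(M)\to H_1(X)$ kills $m-3$ of the
meridians and sends the other three to a basis.

Join the components of $L$ by a tree which is standard with respect to $O$. By
general position it meets the gropes and their caps on the $\lambda_i$ only at its
endpoints. Removing a neighborhood of the tree gives a string link $\mathcal L$
with closure $L$. By (b), $\mathcal L$ becomes trivial when any one $\lambda_i$
is erased. Let $E^*$ be its exterior and $E$ the exterior of the trivial string
link, a handlebody. Then $M=E^*\cup-E$, and $E$ and $E^*$ are homology
handlebodies in which the same boundary classes die.

Suppose that a link $J$ meets a ball $D^2\times I$ in strands parallel to those
of the trivial string link. Tying these strands into $\mathcal L$ gives the
\emph{infected} link $J^*$, whose exterior is that of $J$ with $E$ replaced by
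$E^*$. The $m$ generators of $\pi_1E$ can be made to represent any prescribed
elements of $\pi_1(S^3\setminus J)$. See \cite{CFT}.

\begin{lem}\label{gropes}
If $J$ is smoothly slice, then $J^*$ bounds disjointly embedded framed gropes of
every height in $B^4$.
\end{lem}

\begin{proof}
Let $E_0$ be the exterior of the twelve trivial strands coming from $O$. The
bottom stage of the grope for $R_r$, together with the stage bounded by
$[w_1,w_2]$, is a grope of height $1.5$ in $E_0$ with tips $w_1,w_2,w_3$. Push it
slightly into $E_0\times I$. The $w_i$ are null-homotopic in $E_0$, so they bound
immersed caps at deeper levels, disjoint from all the bodies. Each $w_i$ has the
Seifert framing, since it bounds a further stage in $E_0$. Hence the framing
obstructions of the caps are even and can be removed by cusp homotopies. By grope
height raising \cite[2.7]{FQ}, the $R_r$ bound disjoint framed gropes of any
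height in $E_0\times I$. Parallel copies of the $R_r$ bound parallel copies of
these gropes. Finally, $J^*$ is a band sum of $J$ with such parallel copies.
\end{proof}

\section{Potentials}\label{sec:pot}

Fix a prime $p\geq5$ and put $k=\F_p$. In this section and the next, homology has
coefficients in $k$.

\subsection{Boxes}
We work with finite local $k$-algebras with residue field $k$ in which $a^p=0$
for every $a$ in the maximal ideal $\m$. A \emph{box} $U$ is the spectrum of a
free one, $\cO(U)=k[x_1,\dots,x_N]/(x_1^p,\dots,x_N^p)$. Maps to boxes lift along
surjections of such algebras. A map of boxes with injective derivative at the
origin is, in suitable coordinates, the inclusion of a coordinate subspace. Its
image is a \emph{sub-box}.

The de Rham complex $\Omega(U)$ is the exterior algebra over $\cO(U)$ on the
$dx_i$. The rule $x\mapsto x^{p-1}dx$ induces the Cartier isomorphism
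\begin{equation}\label{cartier}
{\textstyle\bigwedge}(\m/\m^2)\cong H(\Omega(U),d),
\end{equation}
which is natural for maps of boxes. Write $\int_U$ for the coefficient of
$\prod x_i^{p-1}dx_i$. It vanishes on exact forms.

For $f\in\cO(U)$, the \emph{Koszul homology} of $f$ is the homology of
$(\Omega(U),df\wedge)$. It is an $\cO(U)$-module annihilated by the partial
derivatives of $f$, and $d$ induces a differential on it.

\subsection{The gauge group}
Let $G$ be the Frobenius kernel of $SL_2$, a three-dimensional box. For a group
$\cG$ which is a box, write $\delta$ for the group coboundary on forms on the
powers $\cG^n$. Cochains are normalized: they vanish when any argument is set
equal to $1$.

\begin{lem}\label{group}
There are a central extension $\cG\to G$, which is a box of dimension at most
$6$, and cochains $\varphi\in\cO(\cG^3)$ and $\theta\in\Omega^1(\cG^2)$ with
\[
\delta\varphi=0,\qquad d\varphi=\delta\theta,\qquad
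\theta=A(x_1,dx_2)+\text{higher terms}.
\]
Here $A$ is a bilinear form on $\g=\operatorname{Lie}\cG$, and $B=A+A^T$ is
nondegenerate both on $\g$ and on $\mathfrak z=\ker(\g\to\fsl_2)$.
\end{lem}

\begin{proof}
Consider the double complex $\Omega^q(G^n)$ with its cup product. By
\eqref{cartier} its $d$-cohomology is $\bigwedge^q(V^{\oplus n})$, where
$V=\fsl_2^*$. The cosimplicial space $V^{\oplus\bullet}$ has cohomology $V$, in
degree one. For $q\leq4$ its $q$th exterior power is a summand of its $q$th
tensor power, so has cohomology only for $n=q$. It follows that the total
cohomology has $H^2=V$, and that $H^4$ is a quotient of $\operatorname{Sym}^2V$
via the cup product.

For a suitable sign, the forms
\[
\omega=\tfrac12\tr(g_1^{-1}dg_1\wedge dg_2\,g_2^{-1}),\qquad
\chi=\pm\tfrac16\tr(g^{-1}dg)^3
\]
add up to a total cocycle of degree four. This standard identity \cite{We} holds
over $\Z[1/6]$. Write its class as $\sum_{i=1}^r\mu_i\xi_i^2$, with $r\leq3$,
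$\mu_i\in k^\times$ and $\xi_i\in H^2$. Represent $\xi_i$ by $\vartheta_i+\gamma_i$,
where $\vartheta_i\in\Omega^1(G)$ and $\gamma_i\in\cO(G^2)$.

The $\gamma_i$ are group cocycles. Let $\cG$ be the central extension they
define, with new coordinates $a_i$ such that $a_i^p=0$ and
$\delta a_i=\gamma_i$. On $\cG$ the class $\xi_i$ is represented by the one-form
$\tilde\vartheta_i=\vartheta_i\pm da_i$. Hence
$\omega+\chi-\sum\mu_i\tilde\vartheta_i\cup\tilde\vartheta_i$ has a primitive, with
components $\varphi\in\cO(\cG^3)$, $\theta\in\Omega^1(\cG^2)$ and
$\beta\in\Omega^2(\cG)$. After adjusting signs, $\delta\varphi=0$,
$d\varphi=\delta\theta$ and
\[
d\theta+\delta\beta=\omega-\sum\mu_i\tilde\vartheta_i\cup\tilde\vartheta_i .
\]
By normalization the lowest terms of $\theta$ are $A(x_1,dx_2)+A'(dx_1,x_2)$.
Changing the primitive by the coboundary of the function $A'(x_1,x_2)$ makes
$A'=0$. At the identity $\delta\beta$ affects only the antisymmetric part of $A$.
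Therefore
\[
B(x,y)=\tr(xy)\pm2\sum\mu_i\tilde\vartheta_i(x)\tilde\vartheta_i(y),
\]
where the trace is taken in $\fsl_2$. The projection to $\fsl_2$ and the
$\tilde\vartheta_i$ identify $\g$ with $\fsl_2\oplus k^r$, and both nondegeneracy
statements follow.
\end{proof}

\subsection{Charts}\label{sec:charts}
Let $Y$ be a compact connected based manifold. The scheme
$\operatorname{Hom}(\pi_1Y,\cG)$ has tangent space $H^1(Y)\otimes\g$. So it is
defined by an ideal $I_Y\subset\m^2$ in a box $U_Y$ with that tangent space. A map
$Y'\to Y$, with a path between the base points, induces a map of these schemes.
Choose a lift $j\colon U_Y\to U_{Y'}$ and call it a \emph{restriction map}. Its
derivative is restriction on $H^1$. For disconnected manifolds take products over
the components.

A \emph{connection} assigns an element $a(\sigma)\in\cG(\cO(U_Y))$ to each
singular 1--simplex. Its \emph{curvature} on a 2--simplex is
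$a_{01}a_{12}a_{02}^{-1}$. Choose a path from the base point to each point of
$Y$, and lift the values of the universal representation. This gives a connection
$a_Y$ which is flat modulo $I_Y$. Modulo $\m I_Y$ its curvature is a 2--cocycle
with values in $\g\otimes I_Y/\m I_Y$. Evaluating it defines a map
\[
o_Y\colon H_2(Y)\otimes\g^*\longrightarrow I_Y/\m I_Y,
\]
which is independent of the choices and natural under restriction maps. This map
is onto, for otherwise the universal representation would lift to a larger
quotient of $\cO(U_Y)$. By Nakayama's lemma:
\begin{itemize}
\item[$(*)$] If $H_2(Y')\to H_2(Y)$ has cokernel of dimension $c$, then $I_Y$ is
generated by $j^*I_{Y'}$ and at most $6c$ further elements.
\end{itemize}

\subsection{The potential of a 3--manifold}

\begin{lem}\label{potential}
Each closed 3--manifold $N$ has a function $f_N\in\m^3\subset\cO(U_N)$, additive
under disjoint union and with $f_{-N}=-f_N$, such that:
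\begin{enumerate}
\item For $y\in H^1(N)$ and $x\in\g$, the derivative of $f_N$ in the direction
$y\otimes x$ is $\pm o_N(PD(y)\otimes B(x,\cdot))$ modulo $\m I_N$. In particular
the partial derivatives of $f_N$ generate $I_N$.
\item If $N$ is the boundary of a compact 4--manifold $C$, then $j^*f_N\in I_C^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The labellings of the edges of an $n$-simplex by $\cG$ form a box. The flat
labellings form a sub-box $\cG^n$, whose ideal $\mathfrak i$ is generated by the
curvature. Regard $\theta$ as a form on labellings of a triangle, depending on
$a_{01}$ and $a_{12}$.

On labellings of a tetrahedron there is a function $\Phi$ which restricts to
$\varphi$ and satisfies $d\Phi\equiv\delta\theta$ modulo $\mathfrak i\Omega^1$.
Indeed, in coordinates $(x,u)$ with $\mathfrak i=(u)$ we have
$\delta\theta\equiv d\varphi(x)+\sum b_i(x)du_i$, and
$\Phi=\varphi+\sum b_iu_i$ will do. On a 4--simplex, $\delta\Phi$ and all its
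partial derivatives lie in $\mathfrak i$. Hence $\delta\Phi\in\mathfrak i^2$.

For a singular 3--cycle $\zeta$ let $\CS(a,\zeta)$ be the sum of $\Phi$ over the
simplices of $\zeta$. Since $\delta\theta$ sums to zero, the derivatives of $\CS$
with respect to the edge labels lie in the curvature ideal. So if two connections
are flat and equal modulo an ideal $I$, their values of $\CS$ agree modulo $I^2$.
If $\zeta$ is a boundary, these values lie in $I^2$.

Put $f_N=\CS(a_N,\zeta)$ for a fundamental cycle $\zeta$. For (ii), choose the
paths in $C$ to extend those in the components of $N$. Then $a_C|_N\equiv j^*a_N$
modulo $I_C$, and $\zeta$ bounds in $C$.

For (i), write $a$ for the linearized labelling and $\dot a$ for its variation.
The linear part of $\delta\theta$ is
$A(\delta a\cup\dot a)-A(a\cup\delta\dot a)$. The conditions on $\Phi$ then force
its quadratic part to be $-A(a\cup\delta a)$, up to a quadratic form in
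$\delta a$. Thus, when $\dot a$ is a cocycle, the linear part of
$d\Phi-\delta\theta$ is
\[
-A(\dot a\cup\delta a)-A(\delta a\cup\dot a).
\]
The derivative of $a_N$ in the direction $y\otimes x$ is, modulo $\m$, a cocycle
in that class. Modulo $\m I_N$ the derivative of $f_N$ is therefore the displayed
expression evaluated on $\zeta$, with the curvature cocycle in place of
$\delta a$. Commutativity of the cup product in cohomology gives the formula in
(i). The derivatives generate $I_N$ because $o_N$ is onto and $B$ is
nondegenerate. Finally $f_N\in\m^3$ because $f_N(0)=0$ and $I_N\subset\m^2$.
\end{proof}

Congruences such as (ii) are turned into equalities by the following case of
Tougeron's implicit function theorem.

\begin{lem}\label{correct}
Let $j\colon U'\to U$ be a map of boxes, let $f\in\m^3\subset\cO(U)$, and let $J$
be the ideal generated by the pullbacks of the partial derivatives of $f$. If
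$j^*f-g\in J^2$, then $j$ can be changed modulo $J$ so that $j^*f=g$. This changes
neither $J$ nor the derivative of $j$ at the origin.
\end{lem}

\begin{proof}
Let $v$ be the column of pulled back derivatives, and write $j^*f-g=v^TSv$. For a
square matrix $P$ over $\cO(U')$, Taylor expansion gives
\[
f(j+Pv)=f(j)+v^TPv+v^TP^TQ(P)Pv,
\]
where $Q(P)$ is polynomial in $P$ with coefficients in $\m$. Solve
$P=-S-P^TQ(P)P$ by iteration. The column $v$ changes by elements of $\m J$, and
$J\subset\m^2$.
\end{proof}

\section{Proof of Lemma~\ref{count}}\label{sec:count}

The idea is to produce a nonzero polynomial in a variable $\hbar$. Its degree is
bounded in terms of $b=\dim H_2(Z)$, while almost every $\Lambda_i$ contributes a
factor of $\hbar$.

\subsection{Cutting}\label{sec:cut}
Make the map to $\Theta$ transverse to the midpoints of the circles on the
complement of the $X_{\Lambda_i}$. For each edge $e$ keep the component $Y_e$ of
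the preimage which contains $T_e$. The $Y_e$ are disjoint, and
$\partial Y_e=T_e$.

The kernel of $H_1(T_e)\to H_1(Y_e)$ is a line, spanned by some
$rz_h+sz_{\bar h}$. This class also bounds in the plumbing region $D^2\times D^2$.
The two null-homologies form a 2--cycle in $Z$ of square $\pm rs$, and the cycles
for different edges are disjoint. So $rs\neq0$ for at most $b$ edges. Discard the
graphs containing such an edge. At least $n-b$ graphs remain, and for each of
their edges exactly one of $z_h,z_{\bar h}$ vanishes in $H_1(Y_e)$.

Let $Z_1$ be the union of the remaining $X_\Lambda$ with neighborhoods of their
$Y_e$, and let $Z_0$ be the closure of its complement. The boundary $N$ of $Z_0$
has one component $N_v$ for each vertex. It is the union of $Q_v$ with a copy of
$Y_e$ for each half-edge $h$ at $v$. Let $Y_h$ be the Dehn filling of that
oriented copy which kills $z_{\bar h}$.

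Write $f_h$ for the potential of $Y_h$ and $H_h$ for its Koszul homology. Let
$S_h\subset H_h$ be the subspace annihilated by all entries of $z_h-1$, where
$z_h$ now denotes the holonomy in $SL_2$. The entries of $\Ad z_h-1$ generate the
same ideal.

\subsection{An edge}\label{sec:edge}
Call the two halves of $e$ plus and minus, so that $\alpha=z_+$ survives in
$H_1(Y_e)$ and $\beta=z_-$ dies. Attaching a 2--handle to $Y_+\times I$ along
$\alpha$ gives a 4--manifold $C$ with boundary $Y_+\sqcup Y_-$. It is also
obtained from $Y_-\times I$ by attaching a 2--handle along $\beta$. So we may
identify $U_C$ with $U_{Y_-}$, and then $I_C$ is generated by $I_{Y_-}$ and the
coordinates of the holonomy of $\beta$ in $\cG$.

The map $H_2(Y_+)\to H_2(C)$ is onto. By $(*)$ and Lemmas~\ref{potential} and
\ref{correct} there is a restriction map
\[
j_e\colon U_{Y_-}\to U_{Y_+},\qquad j_e^*f_+=-f_-,\qquad j_e^*I_{Y_+}=I_C .
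\]
Its derivative is injective. The pairing
$\langle x,x'\rangle=\int_{U_{Y_-}}j_e^*x\wedge x'$ descends to $H_+\otimes H_-$,
and there it vanishes on the image of $d$.

\smallskip\noindent\textbf{Claim.} \emph{If $x\in S_+$, $x'\in S_-$ and $dx'=0$
in $H_-$, then $\langle x,x'\rangle=0$.}
\smallskip

Choose $y\in H^1(Y_+)$ with $y(\alpha)=1$. Its dual is the meridian disk of the
filling plus a chain in $Y_e$. Lemma~\ref{potential}(i) and the naturality of $o$
show that, for $u\in\g$,
\[
j_e^*\,\partial_{y\otimes u}f_+\equiv\pm B(u,\beta)\pmod{I_{Y_-}+\m I_C}.
\]
Thus, modulo $I_{Y_-}$, these derivatives are obtained from the coordinates of
$\beta$ by a matrix whose constant term is $\pm B$. Let $\kappa$ be the upper
right entry of $\beta$ in $SL_2$. Inverting the matrix gives a vector field $\xi$
along $j_e$ with $\xi f_+\equiv\kappa$ modulo $I_{Y_-}$. At the origin
$\xi=y\otimes u$, where $B(u,\cdot)=\pm d\kappa$. So $u$ is nonzero and orthogonal
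to $\mathfrak z$, and it has nonzero image in $\fsl_2$ by Lemma~\ref{group}.

Hence some entry $\tau$ of $\alpha-1$ has $\xi\tau$ a unit. We have
$j_e^*\tau\in I_C$, so after subtracting an element of $I_{Y_+}$ we may assume
$j_e^*\tau=0$. Still $\xi\tau$ is a unit, and $\tau$ annihilates $x$. Choose a
cycle representing $x$ and write $\tau x=df_+\wedge\eta$. Pull this equation back
along $j_e+\varepsilon\xi$, where $\varepsilon^2=0$ and $d\varepsilon=0$. With
$\kappa'=\xi f_+$, the coefficient of $\varepsilon$ has the form
\[
(\xi\tau)\,j_e^*x=d\kappa'\wedge\eta_0-df_-\wedge\eta_1,\qquad
df_-\wedge\eta_0=0 .
\]
In $H_-$ we have $\kappa'x'=0$, and so
$d\kappa'\wedge x'=d(\kappa'x')-\kappa'dx'=0$. Dividing by $\xi\tau$ and pairing
with $x'$ proves the claim.

\subsection{A vertex}\label{sec:vertex}
Form the boundary connected sum of $\natural^9S^1\times B^3$ and the
$Y_h\times I$, for $h$ at $v$. Attach 2--handles along the $R_r$. The result is a
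cobordism $C_v$ from $\coprod Y_h$ to $N_v$. By property (a), the 2--handles do
not change $H_1$, and $H_2(N_v)\to H_2(C_v)$ is onto. So we may identify
\[
U_{C_v}=\prod_hU_{Y_h}\times\cG^9,
\]
where the last factor records the $l_i$. As before, there is a restriction map
$j_v\colon U_{C_v}\to U_{N_v}$ such that $j_v^*f_{N_v}=\sum f_h$ and
$j_v^*I_{N_v}$ generates $I_{C_v}$. Let $i_v$ be its restriction to
$l_1=\dots=l_9=1$.

Fix one graph $\Lambda$. Let $\psi_0$ be a Koszul cycle for $f_\Lambda=\sum f_{N_v}$
on $U_\Lambda=\prod_{v\in\Lambda}U_{N_v}$. Let $\Psi\in\bigotimes_hH_h$ be the class
of its pullback under $\prod i_v$.

\smallskip\noindent\textbf{Claim.} \emph{For any three half-edges $h_1,h_2,h_3$ at
one vertex, $\Psi$ is a sum of tensors each of which has its $h_i$-factor in
$S_{h_i}$ for some $i$.}
\smallskip

The Koszul class of the pullback of $\psi_0$ under $\prod j_v$ is annihilated by
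$I_{C_v}$. This ideal contains the entries of $w-1$, for the word $w$ of
\eqref{word}. At the given vertex substitute for $l_i$ a lift of
$1+\varepsilon_iu_i$, where $u_i\in\fsl_2$, $\varepsilon_i^2=0$ and
$d\varepsilon_i=0$. At the other vertices put $l_i=1$. Then
\[
w-1=\varepsilon_1\cdots\varepsilon_9\,[[P_1,P_2],P_3],\qquad
P_i=\ad u_{3i}\,\ad u_{3i-1}\,(1-\Ad z_{h_i})u_{3i-2}.
\]
The potential does not depend on the $\varepsilon_i$. Taking the coefficient of
$\varepsilon_1\cdots\varepsilon_9$ shows that the entries of $[[P_1,P_2],P_3]$
annihilate $\Psi$.

The operators $\ad u\,\ad u'$ span $\operatorname{End}(\fsl_2)$. Taking linear
combinations, we may therefore replace $P_i$ by $\nu_iy_i$, where $\nu_i$ is any
entry of $\Ad z_{h_i}-1$ and $y_i\in\fsl_2$ is arbitrary. Hence
$\nu_1\nu_2\nu_3\Psi=0$ for all such entries. The kernel of a tensor product of
linear maps is the sum of the kernels in the separate factors, which gives the
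claim.

\subsection{One graph}\label{sec:one}
Let $U'_\Lambda$ be the product of the $U_{Y_-}$ over the edges of $\Lambda$. The
maps $(j_e,\mathrm{id})$ followed by the $i_v$ define
$\iota_\Lambda\colon U'_\Lambda\to U_\Lambda$, and $\iota_\Lambda^*f_\Lambda=0$.
Give $\Omega(U_\Lambda)[[\hbar]]$ the differential
\[
D=\hbar d+df_\Lambda\wedge .
\]
The functional $\ell_\Lambda=\int\iota_\Lambda^*$ vanishes on the image of $D$.

\smallskip\noindent\textbf{Claim.} \emph{If $D\psi=0$, then $\ell_\Lambda(\psi)$
is divisible by $\hbar$.}
\smallskip

Write $\psi=\psi_0+\hbar\psi_1+\cdots$. Then $\psi_0$ is a Koszul cycle, and
$d\psi_0$ is a Koszul boundary. So the class $\Psi$ of \ref{sec:vertex} is
$d$-closed. The constant term of $\ell_\Lambda(\psi)$ is the contraction of $\Psi$
by the pairings of \ref{sec:edge}.

Choose graded splittings $H_h=\operatorname{im}d\oplus K_h\oplus K'_h$, with
$\ker d=\operatorname{im}d\oplus K_h$, such that $S_h$ is the sum of its
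intersections with the three summands. To do so, split $S_h\cap\ker d$ and $S_h$
first, and then extend. Projection to $K_h$ preserves $S_h$ and is $d$-homotopic
to the identity. Applying it in every factor changes $\Psi$ by a $d$-boundary. This
preserves both the contraction and the conclusion of \ref{sec:vertex}.

Now split each $K_h$ into $K_h\cap S_h$ and a complement, and expand $\Psi$. By
\ref{sec:vertex}, a nonzero component has at most two factors from the
complements at each vertex. As $\Lambda$ is dense, some edge has both of its
factors in the spaces $K_h\cap S_h$. By \ref{sec:edge} that component contracts
to zero. The claim follows.

\subsection{All the graphs}\label{sec:many}
Let $j\colon U_{Z_0}\to U_N=\prod U_\Lambda$ be a restriction map, and let $J$ be
generated by $j^*I_N$. By Mayer--Vietoris, $H_2(N)\to H_2(Z_0)$ has cokernel of
dimension at most $b$. So $I_{Z_0}=J+(g_1,\dots,g_s)$ with $s\leq6b$, by $(*)$. By
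Lemmas~\ref{potential} and \ref{correct} we may arrange that
\[
j^*f_N=\sum g_ig_i',\qquad g_i,g_i'\in I_{Z_0}\subset\m^2 .
\]
Enlarge $U_N$ to a box $U$ by adding $2s$ coordinates $t_i,t'_i$, and put
$f=f_N-\sum t_it_i'$. Then $f$ pulls back to zero under each of the maps
\[
(j,g,g')\colon U_{Z_0}\to U,\qquad
\iota=\Bigl(\prod\iota_\Lambda,0,0\Bigr)\colon\prod U'_\Lambda\to U .
\]

The derivative of $\iota$ is injective. Its image $T'$ consists of the classes in
$H^1(N)\otimes\g$ which vanish on the faces and agree on the two copies of each
$Y_e$. Since $X_0$ is simply connected, $T'$ contains the image of
$H^1(Z_1)\otimes\g$. By Mayer--Vietoris, $T'$ and the image of
$H^1(Z_0)\otimes\g$ together span a subspace of the tangent space of $U$ of
codimension
\[
c\leq6b+2s\leq18b .
\]
Restrict $(j,g,g')$ to a suitable sub-box of $U_{Z_0}$. We obtain a sub-box
$U''=\{x_1=\dots=x_r=0\}$ of $U$, on which $f$ vanishes, and a decomposition
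\begin{equation}\label{split}
T_0U=T_0U''\oplus T'\oplus\langle v_1,\dots,v_c\rangle .
\end{equation}
Here each $v_i$ can be taken to be a coordinate vector field of a single factor
$U_\Lambda$, or one of the added coordinate directions.

Let $D=\hbar d+df\wedge$ on $\Omega(U)[[\hbar]]$. The form
$\psi=\prod_{i\leq r}x_i^{p-1}dx_i$ satisfies $d\psi=0$ and $df\wedge\psi=0$, so
$D\psi=0$. For a coordinate field $v$, with contraction $i_v$, put
\[
L_v=Di_v+i_vD=\hbar\partial_v+\partial_vf,\qquad \Xi_v=i_vL_v^{p-1}.
\]
By Jacobson's formula,
\[
D\,\Xi_v+\Xi_vD=L_v^p
=\hbar^p\partial_v^p+\hbar^{p-1}\partial_v^pf+(\partial_vf)^p=0 .
\]
Consider the polynomial
\[
\Pi(\hbar)=\int\iota^*\,\Xi_{v_1}\cdots\Xi_{v_c}\psi .
\]
Its degree is at most $c(p-1)$. The leading part $i_v\partial_v^{p-1}$ of $\Xi_v$
acts on \eqref{cartier} as minus the contraction with $v$. The class of $\psi$ in
\eqref{cartier} is the top exterior power of the annihilator of $T_0U''$. By
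\eqref{split}, the coefficient of $\hbar^{c(p-1)}$ in $\Pi$ is nonzero.

At least $n-b-c$ of the graphs contain none of the $v_i$. For such a graph,
$\ell_\Lambda/\hbar$ is integral on cycles by \ref{sec:one}. The cycles form a
direct summand over $k[[\hbar]]$, so it extends from the cycles to an integral
functional $\ell_\Lambda'$, which also vanishes on the image of $D$. The
difference $\ell_\Lambda-\hbar\ell_\Lambda'$ vanishes on cycles, and hence is
null-homotopic after inverting $\hbar$.

The complex $(\Omega(U)[[\hbar]],D)$ is the tensor product of the complexes of the
factors of $U$. The functional defining $\Pi$ is a corresponding tensor product of
chain maps. Since $\psi$ is a cycle, we may replace each of these $\ell_\Lambda$ by
$\hbar\ell'_\Lambda$ without changing $\Pi$. So $\Pi$ vanishes at $\hbar=0$ to
order at least $n-b-c$. Therefore $n-b-c\leq c(p-1)$, and
$n\leq b+pc\leq(18p+1)b$. \hfill$\square$

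\section{Proof of Lemma~\ref{embed}}\label{sec:embed}

Suppose that $Z$ exists, and take it to be connected. We will find a cover
containing arbitrarily many dense graphs and carrying the map required by
Lemma~\ref{count}, but only a bounded amount of second homology.

Choose a finite complex $\mathcal K\simeq Z$ with one vertex. Arrange that it
contains a wedge of circles $\Gamma$ which gives a basis of $H_1(Z;\Q)$, and whose
first three circles are those of $X$. Then $H_i(\mathcal K,\Gamma;\Q)=0$ for
$i\leq2$. The same holds over $\F_q$ for some prime $q$. Edges outside $\Gamma$,
and their lifts, are called \emph{extra}.

\subsection{An RFRS quotient}\label{sec:rfrs}
Put $\pi_{(0)}=\pi_1Z$, and let $\pi_{(i+1)}$ be the kernel of
\[
\pi_{(i)}\longrightarrow\bigl(H_1(\pi_{(i)};\Z)/\text{torsion}\bigr)\otimes\F_q .
\]
Let $P=\pi_1Z/\bigcap\pi_{(i)}$. The image of $\pi_{(i+j)}$ in
$H_1(\pi_{(i)})/\text{torsion}$ is divisible by $q^j$, so the intersection maps
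trivially to that group. Hence the images of the $\pi_{(i)}$ show that $P$ is
residually finite rationally solvable (RFRS).

Such a group has a Linnell skew field $\cD(P)\supset\Q P$, over which dimensions of
homology groups are $L^2$-Betti numbers. For a subgroup $P'$, the map
$\cD(P')\otimes_{\Q P'}\Q P\to\cD(P)$ is injective. See \cite{Ki} and its
references.

Let $\widehat{\mathcal K}$ be the $P$-cover. The covers belonging to the
$\pi_{(i)}$ are regular of $q$-power degree. So their homology relative to the
preimage of $\Gamma$ vanishes in degrees $\leq2$, over $\F_q$ and therefore over
$\Q$. L\"uck's approximation theorem \cite{Lu} gives
\begin{equation}\label{acyclic}
H_i(\mathcal K,\Gamma;\cD(P))=0\qquad(i\leq2).
\end{equation}

Attaching a 2--cell along an element of $\bigcap\pi_{(i)}$ does not change the
first Betti numbers of these finite covers. By the same theorem it does not change
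$\dim H_1(\mathcal K;\cD(P))$. So every 1--cycle of $\widehat{\mathcal K}$ is a
boundary over $\cD(P)$. Together with \eqref{acyclic} for $i=2$, this gives:
\begin{itemize}
\item[$(**)$] A $\cD(P)$-linear combination of 1--cycles of
$\widehat{\mathcal K}$ is determined by its coefficients on the extra edges.
\end{itemize}

\subsection{An infinite cyclic cover}
We use Kielak's theorem \cite[Theorem~5.2]{Ki} in the following form. Let $P$ be a
finitely generated RFRS group, and let $C_*$ be a complex of finitely generated
free $\Q P$-modules which is $\cD(P)$-acyclic in degrees $\leq2$. Then there are a
finite index subgroup $H$ and an antipodally symmetric open subset of
$H^1(H;\mathbb R)$, whose closure contains $H^1(P;\mathbb R)$, with the following
property. For each $\phi$ in that subset, $C_*$ is acyclic in degrees $\leq2$ over
the Novikov completion of $\Q H$ in the direction $\phi$.

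Apply this to the chains of $(\mathcal K,\Gamma)$. We obtain an epimorphism
$\phi\colon H\to\Z$ for which both Novikov completions are acyclic in degrees
$\leq2$. Let $P'=\ker\phi$. Let $Z_\infty$ be the cover of $Z$ belonging to $P'$,
and $\Gamma_\infty$ the corresponding cover of $\Gamma$.

Changing coefficients to $\Q((t))$ shows that $H_2(Z_\infty;\Q)$ is a torsion
$\Q[t^{\pm1}]$-module. The ranks of the boundary matrices over $\Q(t)$ and
$\F_p(t)$ agree for almost all $p$. So we can fix $p\geq5$ with
\begin{equation}\label{finite}
\dim H_2(Z_\infty;\F_p)<\infty .
\end{equation}

\subsection{A map to a graph}\label{sec:map}
Give the edges of $\widehat{\mathcal K}$ integer heights, equivariantly with
respect to $\phi$. Truncating a Novikov chain shows that each extra edge occurs in
a finite 1--cycle whose other extra edges are all higher. Its endpoints are
therefore joined by a path using only edges over $\Gamma$ and higher extra edges.
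The same is true with ``lower'' in place of ``higher''. There are finitely many
$H$-orbits of edges, so the differences in height can be bounded by a constant
$C$.

Let $\Delta$ consist of all edges over $\Gamma$ and the extra edges with height in
$[0,C]$. By induction on height, $\Delta$ is connected. The quotient $\Delta/P'$ is
$\Gamma_\infty$ with finitely many edges added.

Consider the $\cD(P')$-span of the cycles of $\Delta$, inside the vector space
whose basis is the set of edges of $\Delta/P'$. It is finite dimensional by $(**)$.
So only finitely many edges of $\Delta/P'$ occur in it. Call the other edges of
$\Gamma_\infty$ \emph{free}.

Map $\Delta/P'$ to a wedge of circles, one for each free edge, by collapsing
everything else. No embedded circle in $\Delta$ passes over a free edge. So the
induced homomorphism kills $\pi_1\Delta$ and factors through $P'$. Composing with
$\pi_1Z_\infty\to P'$ extends the collapsing map from $\Gamma_\infty$ to
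$Z_\infty$.

\subsection{The contradiction}
The preimage of $X$ in $Z_\infty$ is the plumbing along the 6--valent subgraph of
$\Gamma_\infty$ lying over the first three circles. The deck group $\Z$ acts
cocompactly on this graph. So the subgraph $\Lambda$ spanned by the vertices in a
long enough interval of heights is dense.

Cut $Z_\infty$ along the lifts of a closed hypersurface dual to $\phi$. Let $Z_n$
be the union of $n$ consecutive fundamental domains, and let $DZ_n$ be its double.
By \eqref{finite} and Mayer--Vietoris, $\dim H_2(DZ_n;\F_p)$ is bounded
independently of $n$. On the other hand, as $n$ grows, $Z_n$ contains arbitrarily
many disjoint translates of $X_\Lambda$ with all edges free. Fold $DZ_n$ onto
$Z_n$, apply the map of \ref{sec:map}, and collapse the unused circles. This
verifies the hypothesis of Lemma~\ref{count}, whose conclusion fails for large
$n$. \hfill$\square$

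\section{Proof of Theorem~\ref{main}}\label{sec:main}

Both examples are infections of smoothly slice links. They bound gropes of every
height by Lemma~\ref{gropes}.

\subsection{The link}
First, $L$ is not slice in a rational homology ball. If it were, the union of $X$
and the exterior of the disks along $M$ would be a closed manifold excluded by
Lemma~\ref{embed}.

We pass to two components by a covering link argument, as in \cite{CK}. Order the
strands of $\mathcal L$ so that $\lambda_1$ is first and $\lambda_2$ is last. Let
$J=x\cup y$ be an unlink, and let $y_i$, $i\in\Z$, be the lifts of $y$ to the
infinite cyclic cover of $S^3\setminus x$. Join a point to $y$ by $m$ arcs which
miss the interior of a spanning disk for $y$, and whose lifts from one point end
on $y_1,\dots,y_m$. Infect $J$ in a neighborhood of these arcs, parametrized so
that $y_1\cup\dots\cup y_m$ is the standard closure of the lifted trivial string
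link.

Suppose that $J^*$ is slice in a rational homology ball. Choose a prime $r\geq2m$
for which this ball is $\F_r$-acyclic. The $r$-fold cyclic cover branched along
the disk for $x$ is again $\F_r$-acyclic, and the lifts of the other component are
slice in it. Keep only the lifts numbered $1,\dots,m$. One lift of the infection
ball retains all its strands. Every other lift loses its first or its last strand,
and so becomes trivial. The remaining link is $L$, a contradiction. This proves
(ii).

\subsection{The knot}
For $1\leq i\leq3m$ let $T_i$ be the twist knot with Alexander polynomial
$\Delta_i=n_it^2-(2n_i+1)t+n_i$, where $n_i=9i+5$. Its determinant $4n_i+1$ is
divisible by $3$ but not by $9$. In particular the $\Delta_i$ are irreducible and
pairwise coprime.

Let $T=T_1\#\cdots\#T_{3m}$. Its double branched cover $\Sigma$ is a connected sum
of lens spaces. Choose $x_i$ in the commutator subgroup of the group of $T_i$,
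mapping to a generator $a_i$ of the fundamental group of the $i$th lens space.
Infect $T$ so that the generators of $\pi_1E$ represent
\[
\eta_j=x_{3j-2}\,x_{3j-1}\,x_{3j},\qquad 1\leq j\leq m .
\]
The knot of the theorem is $K=T^*\#-T$.

The handlebody $E$ lifts to all cyclic covers. So $T^*$ and $T$ have the same
Alexander module. The double branched cover $\Sigma^*$ of $T^*$ is $\Sigma$ with
two copies of $E$ replaced by $E^*$. It has the same first homology and linking
form as $\Sigma$.

\subsection{A branched cover}\label{sec:cover}
Suppose that $K$ is homologically ribbon, with disk exterior $V$, and put
$\mathcal A=H_1(V;\Z[t^{\pm1}])$. For any prime $r$, the homology of
$(V,\partial V)$ over $\F_r[t^{\pm1}]$ is torsion, and by hypothesis it vanishes in
degree one. Duality and universal coefficients give $H_2(V;\F_r[t^{\pm1}])=0$.
Hence $\mathcal A$ has no $\Z$-torsion. As the $\Delta_i$ are coprime, $\mathcal A$
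is the direct sum of the images of the summands $(\Z[t^{\pm1}]/\Delta_i)^2$ of the
Alexander module of $K$.

The double branched cover of the disk is a rational homology ball with first
homology $\mathcal A/(t+1)$. So the 3--primary part of the metabolizer it defines
in $H_1(\Sigma^*\#-\Sigma)$ is a direct sum of subgroups of the $3m$ summands
$\Z/3\oplus\Z/3$. Each of these subgroups is isotropic. It therefore meets both
factors trivially, and by counting it has order three.

Attach a 3--handle along the connected sum sphere, to get a cobordism $W$ from
$\Sigma^*$ to $\Sigma$. Both ends induce isomorphisms on $H_1(\,\cdot\,;\F_3)$.
By duality, and since $\chi(W)=0$, it is an $\F_3$-homology cobordism.

The character $a_i\mapsto1\in\Z/3$ on $\Sigma^*$ extends over $W$. The resulting
three-fold cover $\widetilde W$ is an $\F_3$-homology cobordism, and hence a
rational one. Call its ends $N^*$ and $N_1$. Let $N_0$ be the cover of $\Sigma$
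for the character $a_i\mapsto1$. Then $N^*$ is $N_0$ with six lifts
$E^{(0)},\dots,E^{(5)}$ of $E$ replaced by $E^*$.

Rationally, $H_1(N_0)$ is the first homology of the complete bipartite graph on
the three sheets and the $3m$ lens spaces. Let $g$ be its rank. Each of $N_0$ and
$N_1$ is the connected sum of $g$ copies of $S^1\times S^2$ with a rational
homology sphere. The two lifts of $\eta_j$ to $\Sigma$ are
$a_{3j-2}a_{3j-1}a_{3j}$ and $a_{3j-2}^{-1}a_{3j-1}^{-1}a_{3j}^{-1}$. So its six
lifts to $N_0$ are the six different hexagons through the corresponding three lens
space vertices. Any two of them are linearly independent, and different values of
$j$ use disjoint sets of edges. Thus a family of lifts containing at most two lifts
of each $\eta_j$ is linearly independent.

\subsection{Closing up}
Glue $\widetilde W$ to $N_0\times I$ along the common part of $N^*$ and $N_0$. The
boundary of the result consists of $N_0$, $N_1$ and six copies of $M=E^*\cup-E$.
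Its Euler characteristic is $6(m-1)$, and its rational first homology is
$H_1(N_0;\Q)$. Make the following attachments.
\begin{itemize}
\item Attach $g$ 3--handles to each of $N_0$ and $N_1$, leaving two rational
homology spheres. This adds $-2g$ to the Euler characteristic.
\item For $1\leq i\leq5$, attach a 2--handle to the $i$th copy of $M$ along the
meridian of $\lambda_i$. This erases $\lambda_i$ from the surgery diagram, so by
(b) the new boundary is $\#^{m-1}S^1\times S^2$. Fill it with
$\natural^{m-1}S^1\times B^3$. Each such filling adds $3-m$.
\item Fill the remaining copy of $M$ with $X$. This adds $m-5$.
\end{itemize}
The resulting manifold $Z'$ has $\chi(Z')=2m-2g+4$.

On first homology these attachments kill $5+(m-3)$ lifts of the $\eta_j$. By
\ref{sec:cover} those lifts, together with the three generators of $H_1(X)$, are
linearly independent. So $H_1(X;\Q)$ injects, and $b_1(Z')=g-m-2$. The boundary of
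$Z'$ consists of two rational homology spheres, so
\[
b_2(Z')=\chi(Z')+2b_1(Z')=0 .
\]
The double of $Z'$ contradicts Lemma~\ref{embed}. This proves (i).
\hfill$\square$

\end{document}
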